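\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\Nm}{\mathbf N}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Superspecial primes of genus $2$ curves and K3 surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an abelian surface over a number field whose geometric endomorphism ring is $\Z$. It is shown unconditionally that $A$ has superspecial reduction at $O(x^{5/6+\ep})$ primes of norm at most $x$. This is the counterpart in genus $2$ of Elkies' bound $O(x^{3/4})$ for the supersingular primes of an elliptic curve. It belongs to a general result on K3 surfaces: if the transcendental lattice has rank $t\ge 3$, then Frobenius has $1$ or $-1$ as an eigenvalue of multiplicity at least $r$ at only $O(x^{t/(2r)+\ep})$ primes. This saves a power of $x$ when $r>t/2$, and no saving is possible in general when $r=t/2$. The proofs use the Artin--Tate formula and an auxiliary polynomial, built by interpolation at CM points, which takes the place of the class equations.
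\end{abstract}

\section{Introduction.}

An abelian surface in characteristic $p$ is \emph{supersingular} if it is geometrically isogenous to a product of supersingular elliptic curves, and \emph{superspecial} if it is geometrically isomorphic to such a product. The Jacobian of a curve is superspecial exactly when the Hasse--Witt matrix of the curve is zero. For the curves
$$C_\alpha:\ y^2=(u^3-1)(u^3-\alpha),\qquad C'_\beta:\ y^2=u(u^2-1)(u^2-\beta),$$
Ibukiyama, Katsura and Oort \cite{IKO86} showed that this happens at the roots of two explicit polynomials $g_p(u)$ and $h_p(u)$. Karl and Morton \cite{KM26} fix $p$ and count the linear factors of these polynomials, and some of their quadratic factors, by means of class numbers.

Here we fix the curve and let $p$ vary. The two families above have split Jacobians, so for them the question is one about elliptic curves. By a theorem of Elkies \cite{El91}, an elliptic curve over $\Q$ without complex multiplication has $O(x^{3/4})$ supersingular primes up to $x$. The reason is that each such prime divides the value at $j$ of a class equation $H_{-D}$ with $D\ll\sqrt p$, by a result of Kaneko \cite{Ka89}. Our first theorem gives a bound of the same kind for the general curve of genus $2$.

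Throughout, $K$ is a number field, $\Nm\p$ is the norm of a prime $\p$ of $K$, and $p$ is its residue characteristic. Finite sets of primes, such as those of bad reduction, are ignored. Implied constants depend on the given variety and on an arbitrary $\ep>0$.

\begin{thm}\label{thm:1}
Let $A$ be an abelian surface over $K$ with $\End(A_{\overline K})=\Z$. Among the primes with $\Nm\p\le x$:
\begin{enumerate}[(a)]
\item the number for which $A_\p$ is superspecial is $O(x^{5/6+\ep})$;
\item the number for which the Frobenius polynomial of $A_\p$ has a repeated root is $O(x^{5/6+\ep})$; this includes all $\p$ for which $A_\p$ is isogenous over $\F_\p$ to the square of an elliptic curve;
\item the number for which this polynomial is $(u^2-\Nm\p)^2$ is $O(x^{5/8+\ep})$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:1}
Let $A$ be the Jacobian of a genus $2$ curve $y^2=f_1(u)f_2(u)f_3(u)$, where the $f_i\in K[u]$ have degree at most $2$; for example, a curve in Rosenhain form. If $\End(A_{\overline K})=\Z$, then $A$ has $O(x^{5/6+\ep})$ supersingular primes of norm at most $x$.
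\end{cor}

The natural setting for the proof is that of K3 surfaces. Let $X$ be a K3 surface over $K$, put $N=\Pic(X_{\overline K})$, and let $t=22-\operatorname{rank}N$. Let $f_\p(u)$ be the characteristic polynomial of Frobenius on the orthogonal complement of $N$ in $H^2(X_{\overline K},\Q_2(1))$. It has degree $t$. We write $r_+(\p)$ and $r_-(\p)$ for the multiplicities of its roots $1$ and $-1$. By the Tate conjecture, which is known for K3 surfaces, $r_+(\p)$ is the number of new independent divisor classes on $X_\p$ that are defined over $\F_\p$.

\begin{thm}\label{thm:2}
If $t\ge3$ and $r\ge1$, then
$$\#\{\p:\ \Nm\p\le x,\ \max(r_+(\p),r_-(\p))\ge r\}\ \ll\ x^{t/(2r)+\ep}.$$
\end{thm}

No hypothesis is made on the endomorphisms of the Hodge structure or on the places of bad reduction. The bound is nontrivial when $r>t/2$. For $r=t/2$ the set may have positive density; see the example in Section 5.

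A K3 surface in characteristic $p$ is called superspecial if its geometric Picard lattice has rank $22$ and determinant $-p^2$.

\begin{thm}\label{thm:3}
If $t$ is odd, then $X_\p$ is superspecial for $O(x^{t/(t+1)+\ep})$ primes of norm at most $x$.
\end{thm}

\begin{cor}\label{cor:2}
A geometrically simple abelian surface over $K$ with quaternionic multiplication has $O(x^{3/4+\ep})$ supersingular primes of norm at most $x$.
\end{cor}

The method also applies to the quadratic factors of $g_p(u)$ and $h_p(u)$. These correspond to primes of degree $2$, which are negligible when primes are ordered by norm, but not when they are ordered by $p$.

\begin{cor}\label{cor:3}
Let $m(u)\in\Z[u]$ be the minimal polynomial of an algebraic number $\alpha\ne0,1$, and assume that the Jacobian of $C_\alpha$ is not of CM type. Then $m(u)$ and $g_p(u)$ have a common factor modulo $p$ for $O(x^{3/4+\ep})$ primes $p\le x$. The same holds for $C'_\beta$ and $h_p(u)$.
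\end{cor}

Earlier bounds in dimension greater than one come from the Chebotarev density theorem, following Serre \cite{Se81}. In this way Wang \cite{Wa24} bounded the supersingular primes of abelian surfaces, and Hui \cite{Hu25} those of abelian varieties and K3 surfaces. Their unconditional bounds save a power of $\log x$. For split reductions, see \cite{Wa22}. Zero-free half-planes $\operatorname{Re}s>\theta$ for Hecke $L$-functions, with $\theta$ close to $7/8$, have recently been announced \cite{Op26}, \cite{Li26}. With these the Chebotarev method saves a power of $x$, but its error term keeps the exponent above $\theta$. The exponents in Theorem \ref{thm:1} and in the three corollaries are below this limit, and our proofs do not use those results. We do not claim to improve on what follows from the full generalized Riemann hypothesis.

Two cases remain out of reach. For a general $A$ we do not bound the supersingular primes which are not superspecial, and we do not bound the superspecial primes of a surface with real multiplication. The true orders of magnitude are also expected to be much smaller than our bounds. \medskip

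To describe the proof, let $L_\p$ be the orthogonal complement of $N$ in the geometric Picard lattice of $X_\p$. It is negative definite, by the Hodge index theorem. Let $\mathcal P(B)$ be the set of all primes for which $L_\p$ contains a vector $v$ with $0<-v^2\le B$.

\begin{thm}\label{thm:4}
If $t\ge3$ and $B\ge2$, then $\sum_{\p\in\mathcal P(B)}\log\Nm\p\ll B^{t/2+\ep}$.
\end{thm}

Estimates of this type are not new. Shankar, Shankar, Tang and Tayou \cite{SSTT22}, extending a method of Charles \cite{Ch18}, obtain a slightly sharper one by Arakelov theory when $t\ge5$ and $X$ has potentially good reduction everywhere. Tayou \cite{Ta22} carried their method over to bad reduction. They use it in proving that the Picard rank jumps infinitely often. We give a different proof, which covers all cases together and needs no integral model of a Shimura variety.

At a superspecial prime, $L_\p$ has rank $t$ and determinant of size $p^2$. Minkowski's theorem then gives $B\ll p^{2/t}$, for which Theorem \ref{thm:4} says nothing. The saving comes from splitting $L_\p$ under Frobenius: each of the two eigenlattices has determinant $O(\Nm\p)$, so the larger one contains a shorter vector. For $t=3$ this is Kaneko's bound. A similar use of Frobenius to find isogenies of small degree between conjugate superspecial varieties is due to Aubry, Oyono and Vincent, and to K{\i}r{\i}ml{\i} and Pham; see \cite{KP26}. \medskip

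In Section 2 we estimate the degrees of special divisors and show that they contain many points of small height. In Section 3 we construct the auxiliary polynomial and prove Theorem \ref{thm:4}. Theorems \ref{thm:2} and \ref{thm:3} are proved in Section 4, and the results on abelian surfaces in Section 5.

\section{Special divisors and special points.}

Let $T$ be an integral lattice of signature $(2,b)$, where $b=t-2\ge1$. Fix a basis of $T$, and let $\|v\|$ be the corresponding Euclidean norm. Let $\mathcal D$ be a connected component of
$$\{[z]\in\PP(T_\C):\ (z,z)=0,\ (z,\bar z)>0\}.$$
Its points correspond to the positive planes in $T_{\mathbb R}$. Let $\Gamma$ be the image in $\mathrm{SO}(T)$ of a sufficiently small neat congruence subgroup of the spin group. We assume that $\Gamma$ acts trivially on $T/3T$. We use the following standard facts about $S=\Gamma\backslash\mathcal D$; see \cite{BB66}, \cite{De72}, \cite{Ri10} and \cite{MP15}.

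The quotient $S$ is a smooth quasi-projective variety of dimension $b$ over $\overline\Q$. We fix an embedding $\overline S\subset\PP^n$ of its Baily--Borel compactification over $\overline\Q$. The boundary consists of points and curves, which come from the isotropic lines and planes of $T_\Q$. The Kuga--Satake construction gives a morphism with finite fibers, defined over $\overline\Q$, from $S$ to a moduli space of polarized abelian varieties. The degree of a subvariety of $S$ means the degree of its closure in $\PP^n$, and $h$ denotes the absolute logarithmic Weil height.

For a negative definite sublattice $M\subset T$ of rank $j$, let $\mathcal D_M$ be the set of points orthogonal to $M$. Its image $S_M$ is a closed irreducible subvariety of $S$ of codimension $j$. If $M$ is primitive, then
\begin{equation}\label{eq:2.1}
S_M\subset S_{M'}\quad\Longrightarrow\quad\gamma M'\subset M\ \text{ for some }\gamma\in\Gamma .
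\end{equation}
Indeed, the connected manifold $\mathcal D_M$ is then contained in one of the countably many analytic sets $\gamma\mathcal D_{M'}$, and the positive planes in $M^\perp_{\mathbb R}$ span that space. We write $S_v$ for $S_{\Z v}$, and $S(B)$ for the union of the divisors $S_v$ with $0<-v^2\le B$.

\begin{lem}\label{lem:1}
Let $B\ge2$.
\begin{enumerate}[(a)]
\item We have $\deg S(B)\ll B^{t/2}$.
\item Each $v\in T$ with $0<-v^2\le B$ is equivalent under $\Gamma$ to a vector with $\|v\|\ll B$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume first that the boundary is empty or has codimension at least $2$. The intersection of $\overline S$ with $b-1$ very general complex hyperplanes is then a smooth, connected, complete curve $C\subset S$. It meets every $S_v$, is contained in none, and satisfies $\#(C\cap S(B))=\deg S(B)$.

Cover $C$ by finitely many closed discs. On a neighborhood of each disc choose a holomorphic lift $z(\tau)\in T_\C$ of the inclusion $C\to S$. The functions $(v,z(\tau))$ lie in a vector space of finite dimension. By compactness and Hurwitz's theorem, the nonzero elements of this space have a bounded number of zeros in the disc.

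For $z\in\mathcal D$, changing the sign of the form on the orthogonal complement of the plane of $z$ gives a positive definite form, which depends continuously on $z$. Its value at a real vector $v$ orthogonal to $z$ is $-v^2$. Hence, if $-v^2\le B$ and $(v,z(\tau))$ has a zero in one of the discs, then $\|v\|\ll\sqrt B$. There are $O(B^{t/2})$ such vectors. This proves (a) and (b).

There are two remaining cases: $b=1$ with $T_\Q$ isotropic, and $b=2$ with $T_\Q$ containing an isotropic plane. Both assertions are unaffected by scaling the form and by passing to commensurable lattices and groups. So in the first case $T$ is the lattice of binary quadratic forms. There are $O(B^{3/2})$ reduced definite forms of discriminant at least $-B$, and their coefficients are $O(B)$. In the second case $T$ is the lattice of $2\times2$ matrices, with the group $\mathrm{SL}_2(\Z)\times\mathrm{SL}_2(\Z)$. Every matrix is equivalent to a diagonal one, and the modular correspondences of level at most $B$ have total degree $O(\sum_{k\le B}\sigma_1(k))=O(B^2)$.
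\end{proof}

We say that a point of $S$ is \emph{special of size at most $R$} if it is represented by a plane spanned by orthogonal vectors $e_1,e_2\in T$ with $e_1^2e_2^2\le R$.

\begin{lem}\label{lem:2}
There is a constant $c$ with the following property. Let $R\ge2$, let $v\in T$ satisfy $0<-v^2\le R$, and let $G$ be a form on $\PP^n$ of degree at most $R$ which does not vanish identically on $S_v$. Then $G$ is nonzero at some special point of $S_v$ of size at most $R^c$.
\end{lem}

\begin{proof}
Call an integer or a vector \emph{small} if it is bounded by a power of $R$ whose exponent depends only on the fixed data. We find, for $j=1,\dots,b$, independent small vectors $w_1,\dots,w_j$ such that the primitive lattice $M$ which they span over $\Q$ has these properties: $M$ is negative definite, $S_M\subset S_v$, the degree of $S_M$ is small, and $G$ does not vanish identically on $S_M$. Lemma \ref{lem:1} gives the case $j=1$.

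At every stage, $M_\Q^\perp$ has an orthogonal basis consisting of small vectors of $T$. This is because such a basis is obtained from the $w_i$ by a bounded number of arithmetic operations. When $j=b$, it follows that $S_M$ is the required point.

Suppose $j<b$. Then this orthogonal basis contains vectors $y$ and $y'$ with $y^2<0<y'^2$. As $M$ is primitive of rank less than $t$, one of the basis vectors $e$ of $T$ lies outside $M+3T$. Replacing $e$ by $e+3y'$ if necessary, we may assume that $e$ and $y$ are independent modulo $M_\Q$. For an integer $a$, put
$$w(a)=e+3ay,\qquad M_a=T\cap(M_\Q+\Q\,w(a)).$$
The square of the projection of $w(a)$ to $M_\Q^\perp$ is a quadratic polynomial $q(a)$ with leading coefficient $9y^2<0$. Its coefficients have small numerators and denominators. Hence $M_a$ is negative definite for all $a$ beyond a small bound $a_0$. Moreover,
\begin{equation}\label{eq:2.2}
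\det M_a=\det M\cdot q(a)/i_a^2,\qquad i_a=[M_a:M+\Z w(a)].
\end{equation}
The index $i_a$ divides every coordinate of
$$w_1\wedge\dots\wedge w_j\wedge w(a)\wedge y=w_1\wedge\dots\wedge w_j\wedge e\wedge y\ne0 .$$
So $i_a\le I$, where $I$ is small and independent of $a$. By \eqref{eq:2.2}, no value of $\det M_a$ is taken more than $2I$ times. By \eqref{eq:2.1}, lattices $M_a$ with different determinants give different subvarieties.

Thus, among the first $2I(R\deg S_M+1)$ integers $a>a_0$, we find more than $R\deg S_M$ distinct subvarieties $S_{M_a}$ of codimension $1$ in $S_M$. By B\'ezout's theorem, $G$ does not vanish on all of them. Choose such an $a$, and put $w_{j+1}=w(a)$.

It remains to bound the degree. For every $\gamma\in\Gamma$ we have $\gamma w(a)\equiv e \pmod{3T}$, so $\gamma w(a)\notin M$. By \eqref{eq:2.1}, $S_M$ is not contained in $S_{w(a)}$. Hence $S_{M_a}$ is an irreducible component of $S_M\cap S_{w(a)}$, and
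$$\deg S_{M_a}\le\deg S_M\cdot\deg S_{w(a)}.$$
This is small, by Lemma \ref{lem:1}(a).
\end{proof}

\begin{lem}\label{lem:3}
A special point $s$ of size at most $R$ is algebraic, and $h(s)\ll R^\ep$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the even Clifford algebra of $T$, and put $d=e_1^2e_2^2$. The Kuga--Satake variety at $s$ is $A_s=\Lambda_{\mathbb R}/\Lambda$, with complex structure given by left multiplication by $\pm e_1e_2/\sqrt d$. So $\Z[\sqrt{-d}]$ preserves $\Lambda$ and acts on the tangent space by scalars.

Let $\mathcal O$ be the maximal order of $\Q(\sqrt{-d})$, and let $D$ be its discriminant. The index $[\mathcal O\Lambda:\Lambda]$ is bounded by a fixed power of $2d$, and $\mathcal O\Lambda$ is a direct sum of fractional ideals. Thus $A_s$ has an isogeny of that degree to a product of elliptic curves $E$ with complex multiplication by $\mathcal O$. In particular, $s$ is algebraic. By the Chowla--Selberg formula (see \cite{Co98}), these curves have stable Faltings height
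$$h_F(E)=\frac14\log|D|+\frac12\,\frac{L'(1,\chi_D)}{L(1,\chi_D)}+O(1).$$
We have $L'(1,\chi_D)\ll\log^2|D|$, and Siegel's theorem gives $L(1,\chi_D)\gg|D|^{-\ep/2}$. An isogeny changes $h_F$ by at most half the logarithm of its degree \cite{Fa83}. Hence $h_F(A_s)\ll d^\ep$.

By Faltings' comparison of heights \cite{Fa83}, the Weil height of the moduli point of $A_s$ is $O(1+|h_F(A_s)|)$. Finally, under a fixed morphism with finite fibers, the height of a point is bounded by a linear function of the height of its image.
\end{proof}

\section{Primes with a small divisor class.}

\subsection{The auxiliary polynomial.}

The height of a polynomial is the projective height of its vector of coefficients.

\begin{prop}\label{prop:1}
Suppose that $S\subset\PP^n$ is defined over $K$, and fix a point $s\in S(K)$ which lies on none of the $S_v$. Let $B\ge2$, and let $Y$ be a union of components of $S(B)$ which is defined over $K$. Then there is a form $G$ over $K$ which vanishes on $Y$ and satisfies
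$$G(s)\ne0,\qquad\deg G\ll B^{t/2},\qquad h(G)\ll B^{t/2+\ep}.$$
\end{prop}

\begin{proof}
We may assume that $Y$ is not empty. Let $\overline Y$ be its closure, and put $\delta=\deg\overline Y+\deg\overline S$. By Lemma \ref{lem:1}, $\delta\ll B^{t/2}$. \medskip

\emph{A projection.} Fix a basis, with integral coefficients, of the linear forms over $K$ vanishing at $s$. We choose such forms $\ell_1,\dots,\ell_b$ in succession. We require that $\ell_i$ does not vanish identically on any component of the intersection of $\overline Y$, or of $\overline S$, with $\{\ell_1=\dots=\ell_{i-1}=0\}$. There are at most $\delta$ such components, and none of them is $\{s\}$. So at most $\delta$ proper subspaces have to be avoided, and $\ell_i$ can be chosen with coordinates in $\{0,1,\dots,\delta\}$.

The forms $\ell_1,\dots,\ell_b$ have no common zero on $\overline Y$, and at most $\delta$ common zeros on $\overline S$. In the same way, choose a linear form $\ell_0$ which is nonzero at all of these. Then
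$$\pi=(\ell_0:\dots:\ell_b):\ \overline S\longrightarrow\PP^b$$
is a finite morphism, $\pi(s)\notin\pi(\overline Y)$, and $h(\pi(y))\le h(y)+O(\log\delta)$. The image $\pi(\overline Y)$ is a hypersurface, defined by a squarefree form $f$ over $K$ of degree $k\le\delta$. We take $G=f(\ell_0,\dots,\ell_b)$. Since $h(G)\le h(f)+O(k\log\delta)$, it is enough to prove that
\begin{equation}\label{eq:3.1}
h(f)\ll kB^\ep .
\end{equation}

\emph{The height of $f$.} Let $\mathcal R_m$ be the space of forms of degree $m$ on $\PP^b$. Suppose that $g\in\mathcal R_{2k}$, with coefficients in $\overline\Q$, is not divisible by $f$. Then $g(\ell_0,\dots,\ell_b)$ does not vanish identically on some component $S_v$ of $Y$. Apply Lemma \ref{lem:2} with $R=\max(B,2\delta)$, and then Lemma \ref{lem:3}. We obtain a point of $\pi(Y)$ of height at most $H$ at which $g$ is nonzero, where $H\ll B^\ep$ does not depend on $g$.

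It follows that $f\mathcal R_k$ is exactly the space of forms in $\mathcal R_{2k}$ which vanish at all points of $\pi(Y)$ of height at most $H$. Its annihilator therefore has a basis consisting of evaluations at such points. A subspace and its annihilator have the same height, and this is at most the sum of the heights of the vectors in any basis \cite[\S2.8]{BG06}. Hence
$$h(f\mathcal R_k)\le\dim\mathcal R_{2k}\cdot(2kH+\log\dim\mathcal R_{2k}).$$
The subspace $f\mathcal R_k$ is defined over $K$. By Siegel's lemma, in the form due to Bombieri and Vaaler \cite[\S2.9]{BG06}, it contains a nonzero form $g$ with
$$h(g)\le\frac{h(f\mathcal R_k)}{\dim\mathcal R_k}+O(1)\ll k(H+1).$$
Here we have used $\dim\mathcal R_{2k}\le2^b\dim\mathcal R_k$. Since $f$ divides $g$, Gelfond's inequality \cite[\S1.6]{BG06} gives $h(f)\le h(g)+O(k)$. This proves \eqref{eq:3.1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:4}.}

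The lattice $L_\p$ does not change under extension of $K$, so we may enlarge $K$ freely. Fix an embedding $K\subset\C$, and let $T$ be the transcendental lattice of $X_\C$. It has signature $(2,b)$ with $b=t-2$.

The moduli stack of $N$-polarized K3 surfaces is smooth of dimension $b$ (see \cite{Be04}). Taking an \'etale chart, we obtain a smooth, geometrically connected affine variety $V$ over $K$, a point $P\in V(K)$, and a smooth projective family $\mathcal X\to V$ with fiber $X$ at $P$. It carries line bundles $\mathcal L_i$ which restrict to a basis of $N$. At each point, the Kodaira--Spencer map identifies the tangent space of $V$ with the annihilator of the classes $c_1(\mathcal L_i)$.

After passing to a finite \'etale cover, we may assume that the monodromy on $N^\perp$ lies in $\Gamma$. The period map $\wp:V\to S$ is then an \'etale morphism, and it is defined over a number field \cite{Ri10}, \cite{MP15}. We may take this field to be $K$. The point $s=\wp(P)$ lies on none of the $S_v$, since $T$ contains no nonzero divisor class of $X_\C$.

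We spread out all of these data over $\mathcal O_K[1/n_0]$, where $n_0$ is divisible by $2\det N$ and by the primes ramified in $K$. Thus $V$ is smooth over this ring, $P$ is a section, $\wp$ is a morphism to $\PP^n$, and the statement on the Kodaira--Spencer map holds in all fibers.

\begin{lem}\label{lem:4}
Let $v\in L_\p$, and suppose that $p\nmid n_0v^2$. Let $W$ be the ring of Witt vectors of $\overline\F_\p$. Then there is a point $Q\in V(W)$, congruent to $P$ modulo $p$, such that $v$ extends to a line bundle on $\mathcal X_Q$.
\end{lem}

\begin{proof}
Let $X_0$ be the geometric fiber at $P$ modulo $\p$. The completed local ring of $V_W$ at this point is $W[[y_1,\dots,y_b]]$. By \cite{De81}, the locus over which $v$ extends is defined by a single power series $\phi$ in the maximal ideal. The linear part of $\phi$ modulo $p$ is given by the perfect pairing
$$H^1(X_0,T_{X_0})\times H^1(X_0,\Omega^1_{X_0})\longrightarrow H^2(X_0,\mathcal O_{X_0})$$
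with the class $c_1(v)$. The intersection matrix of $v$ and the $\mathcal L_i$ has determinant $v^2\det N$, which is prime to $p$. So their classes in $H^1(X_0,\Omega^1_{X_0})$ are independent, and $c_1(v)$ is not orthogonal to the annihilator of the $c_1(\mathcal L_i)$. Thus some linear coefficient of $\phi$ is a unit, and $\phi$ has a zero in $(pW)^b$ by Hensel's lemma. The resulting formal line bundle is algebraic, by Grothendieck's existence theorem.
\end{proof}

Let $Z\subset V(\C)$ be the set of points whose fiber has a divisor class $v$ orthogonal to $N$ with $0<-v^2\le B$. By the Lefschetz theorem on $(1,1)$-classes, $Z=\wp^{-1}(S(B))$. This is a divisor, and it is defined over $K$ because it is stable under $\operatorname{Aut}(\C/K)$. Hence the closure $Y$ of $\wp(Z)$ in $S$ is a union of components of $S(B)$ defined over $K$. Let $G$ be the form given by Proposition \ref{prop:1}.

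Fix coordinates $s_0,\dots,s_n\in K$ of $s$. For every prime $\p$, put
$$\lambda_\p=\ord_\p G(s)-\ord_\p G-\deg G\cdot\min_i\ord_\p s_i\ \ge\ 0,$$
where $\ord_\p G$ is the least order of a coefficient of $G$. Since $G(s)\ne0$, the product formula gives
\begin{equation}\label{eq:3.2}
\sum_\p\lambda_\p\log\Nm\p\ \ll\ h(G)+\deg G\cdot(h(s)+1)\ \ll\ B^{t/2+\ep}.
\end{equation}
Now let $\p\in\mathcal P(B)$, with $p>B$ and $p\nmid n_0$. The point $Q$ of Lemma \ref{lem:4} lies on $Z$, as we see by embedding $W[1/p]$ in $\C$ over $K$. So $G(\wp(Q))=0$. Since $\wp(Q)$ and $s$ have the same reduction in $\PP^n$, we get $\lambda_\p\ge1$. The remaining primes of $\mathcal P(B)$ contribute $O(B)$ to the sum in Theorem \ref{thm:4}, which therefore follows from \eqref{eq:3.2}. $\square$ \medskip

\noindent{\bf Remark.} The factor $B^\ep$ comes from Siegel's theorem in Lemma \ref{lem:3}. If the estimate $L'/L(1,\chi_D)\ll\log|D|$ is used there, as it may be when there are no Siegel zeros, the same proof gives $B^{t/2}\log B$.

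\section{The eigenlattices of Frobenius.}

Write $q=\Nm\p$. Let $\Pi$ be the geometric Picard lattice of $X_\p$, and let $F$ be Frobenius. It is an isometry of $\Pi$ of finite order which preserves $N$ and $L=L_\p$. For an $F$-stable lattice $M$, we write $M_\pm=\{v\in M:Fv=\pm v\}$.

We will use the following elementary fact twice. If $M'$ is a nondegenerate sublattice of a nondegenerate lattice $M$, then $M/(M'\oplus M'^\perp)$ embeds in the discriminant group of $M'$. Therefore
\begin{equation}\label{eq:4.1}
\det M'^\perp\ \text{ divides }\ \det M'\cdot\det M.
\end{equation}

\begin{lem}\label{lem:5}
The lattices $L_+$ and $L_-$ have ranks $r_+(\p)$ and $r_-(\p)$, and $|\det L_\pm|\ll q$.
\end{lem}

\begin{proof}
Let $\omega$ run over the $22$ eigenvalues of $F$ on the second cohomology, twisted by $1$. They have absolute value $1$. For $k=1,2$, let $\Pi_k$ be the sublattice of $\Pi$ fixed by $F^k$, and let $\Br_k$ be the Brauer group of $X_\p$ over $\F_{q^k}$. The Tate conjecture holds for K3 surfaces in odd characteristic (see \cite{MP15} and the work cited there). By \cite{Mi75}, it follows that the rank of $\Pi_k$ is the number of $\omega$ with $\omega^k=1$, and that the Artin--Tate formula holds:
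\begin{equation}\label{eq:4.2}
|\Br_k|\cdot|\det\Pi_k|=q^k\prod_{\omega^k\ne1}(1-\omega^k).
\end{equation}
This gives the ranks of $L_\pm$. It also gives $|\det\Pi_+|\le2^{22}q$, since $\Pi_+=\Pi_1$.

The orthogonal sum $\Pi_+\oplus\Pi_-$ contains $2\Pi_2$, so its index in $\Pi_2$ is at most $2^{22}$. Dividing the two cases of \eqref{eq:4.2}, we find that
$$|\det\Pi_-|\le2^{44}\,\frac{|\det\Pi_2|}{|\det\Pi_1|}\le2^{44}\,q\,\frac{|\Br_1|}{|\Br_2|}\prod_{\omega^2\ne1}|1+\omega|.$$
The kernel of $\Br_1\to\Br_2$ is killed by $2$. The $2$-torsion of $\Br_1$ is a quotient of $H^2(X_\p,\mu_2)$, and this group embeds in the geometric cohomology group $(\Z/2\Z)^{22}$, by the Hochschild--Serre spectral sequence. Hence $|\Br_1|\le2^{22}|\Br_2|$, and $|\det\Pi_-|\le2^{88}q$.

Finally, $L_\pm$ is the orthogonal complement of $N_\pm$ in $\Pi_\pm$. The Galois group acts on $N$ through a finite quotient, so there are only finitely many possibilities for the nondegenerate lattices $N_\pm$. The lemma follows from \eqref{eq:4.1}.
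\end{proof}

\noindent{\it Proof of Theorem \ref{thm:2}.} Suppose that $q\le x$ and that $r_+(\p)$ or $r_-(\p)$ is at least $r$. By Lemma \ref{lem:5} and Minkowski's theorem, the definite lattice $L_+$ or $L_-$ contains a vector with $0<-v^2\ll x^{1/r}$. Now apply Theorem \ref{thm:4} with $B$ a suitable multiple of $x^{1/r}$. $\square$ \medskip

Suppose now that $X_\p$ is superspecial. Then $L$ has rank $t$, and $f_\p(u)$ is a product of cyclotomic polynomials $\Phi_d(u)$. Let $L^{(d)}$ be the kernel of $\Phi_d(F)$ on $L$.

\begin{lem}\label{lem:6}
For all but finitely many superspecial primes, at most two of the lattices $L^{(d)}$ are nonzero, and if two are nonzero, then both have determinant $O(p)$.
\end{lem}

\begin{proof}
The order $m$ of $F$ on $L$ is bounded in terms of $t$. The lattices $L^{(d)}$ are mutually orthogonal, and their sum contains $mL$, because the projections onto them belong to $\frac1m\Z[F]$. By \eqref{eq:4.1}, $\det L$ divides $p^2\det N$. So there is an integer $c_0\ge1$, independent of $\p$, such that
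$$\prod_d\det L^{(d)}\ \text{ divides }\ c_0p^2 .$$
If some nonzero $L^{(d)}$ has determinant prime to $p$, then it contains a nonzero vector of bounded square. By Theorem \ref{thm:4}, this happens for only finitely many $\p$. For the other primes with $p>c_0$, every nonzero $L^{(d)}$ accounts for at least one of the two factors $p$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:3}.} Let $\p$ be a prime of norm at most $x$ to which Lemma \ref{lem:6} applies. If only one $L^{(d)}$ is nonzero, then $\deg\Phi_d$ divides the odd number $t$. So $d\le2$, and this lattice is $L_+$ or $L_-$. If two are nonzero, then one of them has rank at least $(t+1)/2$. In either case, Lemmas \ref{lem:5} and \ref{lem:6} give a sublattice of $L$ of rank at least $(t+1)/2$ and determinant $O(x)$. It contains a vector with $0<-v^2\ll x^{2/(t+1)}$, and Theorem \ref{thm:4} completes the proof. $\square$

\section{Abelian surfaces and the polynomials $g_p$ and $h_p$.}

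Let $A$ be an abelian surface over $K$, and let $X$ be its Kummer surface. Then $t=6-\rho(A)$, where $\rho(A)$ is the geometric Picard number. The polynomial $f_\p(u)$ is the characteristic polynomial of Frobenius on the complement of the N\'eron--Severi group in $H^2(A_{\overline K},\Q_2(1))$. If $A_\p$ is supersingular, then $X_\p$ has geometric Picard number $22$, and if $A_\p$ is superspecial, then so is $X_\p$; see \cite[\S\S6--7]{Og79}. \medskip

\noindent{\it Proof of Theorem \ref{thm:1}.} Here $\rho(A)=1$ and $t=5$, so (a) follows from Theorem \ref{thm:3}.

For (b) and (c) we may assume that $\Nm\p=p$, since there are $O(\sqrt x)$ other primes. Write the Frobenius eigenvalues of $A_\p$ as $\xi,\ p/\xi,\ \eta,\ p/\eta$. The roots of $f_\p(u)$ are
$$1,\qquad(\xi\eta/p)^{\pm1},\qquad(\xi/\eta)^{\pm1}.$$
If $\eta=\xi$ or $\eta=p/\xi$, then $r_+(\p)\ge3$. The only other way to have a repeated root is for one of the eigenvalues to be $\pm\sqrt p$. Then its conjugate is also a double root, the Frobenius polynomial is $(u^2-p)^2$, and $r_-(\p)=4$. Now apply Theorem \ref{thm:2} with $r=3$ and $r=4$. $\square$ \medskip

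\noindent{\it Proof of Corollary \ref{cor:1}.} Let $\p$ be a supersingular prime of norm $p\ge17$. The trace of Frobenius is divisible by $p$ and has absolute value at most $4\sqrt p$, so it is zero. Hence the Frobenius polynomial is $u^4+kpu^2+p^2$, with $k\in\Z$ and $|k|\le2$. The factors $f_i$ define a subgroup of order $4$ of $A(K)[2]$. Therefore
$$0\equiv\#A(\F_\p)=1+kp+p^2\equiv2+kp\pmod4 .$$
Thus $k=\pm2$, and Theorem \ref{thm:1}(b) applies. $\square$ \medskip

\noindent{\it Proof of Corollary \ref{cor:2}.} Here $t=3$. At a supersingular prime, the discriminant group of $\Pi$ is $(\Z/p\Z)^{2\sigma}$ with $\sigma\ge1$ \cite{Ar74}. If $p\nmid\det N$, this is the $p$-part of the discriminant group of $L_\p$, which has rank $3$. So $\sigma=1$, and Theorem \ref{thm:3} applies. $\square$ \medskip

\noindent{\it Proof of Corollary \ref{cor:3}.} The curves $C_\alpha$ and $C'_\beta$ have involutions other than the hyperelliptic one, so their Jacobians are isogenous to products of elliptic curves. By hypothesis, one factor has no complex multiplication. Let $j$ be its invariant, and let $K$ be a Galois number field over which all of these objects are defined. Apart from finitely many $p$, a common factor modulo $p$ makes $j$ supersingular modulo some prime $\mathfrak P$ of $K$ over $p$.

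Let $\tau\in\operatorname{Gal}(K/\Q)$ be the Frobenius element of $\mathfrak P$. We may count the primes belonging to each $\tau$ separately. Supersingular invariants lie in $\F_{p^2}$, so $\tau^2j\equiv j\pmod{\mathfrak P}$. For large $p$ this forces $\tau^2j=j$. Let $K_0$ be the fixed field of $\tau$. The prime $\p$ of $K_0$ under $\mathfrak P$ has norm $p$, and $[K_0(j):K_0]\le2$.

Choose an elliptic curve $E$ over $K_0(j)$ with invariant $j$. Let $A$ be $E\times E$ if $j\in K_0$, and the Weil restriction of $E$ to $K_0$ otherwise. Then $A_\p$ is superspecial, and $t=3$ or $4$. If $t=3$, Theorem \ref{thm:3} gives the bound $O(x^{3/4+\ep})$.

If $t=4$, then Frobenius interchanges the two geometric factors of $A$. Its eigenvalues are $\pm\xi$ and $\pm p/\xi$, and on the N\'eron--Severi group they are $1$ and $-1$. So the roots of $f_\p(u)$ are $1,-1,\zeta,\zeta^{-1}$, with $\zeta=-\xi^2/p$. By Lemma \ref{lem:6}, $\zeta=\pm1$ for all but finitely many of these primes. Theorem \ref{thm:2}, with $r=3$, now gives the bound $O(x^{2/3+\ep})$. $\square$ \medskip

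\noindent{\bf Example.} Let $A$ be the Jacobian of $y^2=u^5+1$ over $\Q$. It is geometrically simple, with complex multiplication by $\Q(\zeta_5)$, so $t=4$. For $p\equiv4\pmod5$ the reduction is superspecial, with Frobenius polynomial $(u^2+p)^2$. On $H^2(A_{\overline\Q},\Q_2(1))$, the eigenvalue $1$ occurs four times and $-1$ occurs twice. Frobenius acts trivially on the N\'eron--Severi group, which is defined over $\Q(\sqrt5)$. Hence
$$r_+(p)=r_-(p)=2=t/2$$
for a set of primes of density $1/4$. This shows that Theorem \ref{thm:2} admits no power saving for $r=t/2$, and that Theorem \ref{thm:3} does not extend to even $t$.

\end{document}
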